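\documentclass[12pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\ee}{\mathbf{e}}
\newcommand{\hh}{\mathbf{h}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\bN}{\mathbf{N}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\LE}{\mathrm{LE}}
\newcommand{\capa}{\mathrm{Cap}}
\newcommand{\cvd}{\overset{(d)}{\underset{n\to\infty}{\longrightarrow}}}

\newtheorem{thm}{Theorem}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{crl}[thm]{Corollary}

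\title{Long bridges on non-amenable groups with return exponent $3/2$
converge to Brownian trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a symmetric, finitely supported random walk on an arbitrary
non-amenable group, whose return probabilities are equivalent to
$C\rho^{2n}n^{-3/2}$. We prove that the rescaled range of its bridge
converges to the Brownian continuum random tree. No geometric assumption
is made on the group. The proof combines
\begin{itemize}
\item a linear lower bound on capacities at the spectral radius,
\item an exact formula for non-crossing self-intersections of the bridge,
\item a law of large numbers along the self-intersections of the infinite
loop.
\end{itemize}
When the exponent $3/2$ is replaced by $\alpha\in(3/2,2)$, the
self-intersections of the bridge code the stable tree of index
$1/(\alpha-1)$.
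\end{abstract}

\section{Introduction}

\subsection{Random walk bridges on groups}

The subject of this paper is the shape of long closed trajectories of
random walks. Let $\Gamma$ be a group with neutral element $o$, and let
$\nu$ be a symmetric probability measure whose support is finite and
generates $\Gamma$. Write $p_k=\nu^{*k}(o)$ for the return probabilities
and $\rho=\lim p_{2n}^{1/2n}$ for the spectral radius. By Kesten's theorem
\cite{kesten}, $\rho<1$ if and only if $\Gamma$ is non-amenable. The
\emph{bridge} of length $2n$ is the walk $(Z_0,\ldots,Z_{2n})$ with step
distribution $\nu$, started at $o$ and conditioned on $Z_{2n}=o$. Its range
is $\RR_n=\{Z_0,\ldots,Z_{2n}\}$.

We are mainly interested in walks that satisfy the local limit theorem
\begin{equation}\label{eq:llt}
p_{2n}\sim C_0\,\rho^{2n}\,n^{-3/2}\qquad\text{for some }C_0\in(0,\infty).
\end{equation}
This property has a long history on free groups and free products, see
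\cite{woess}. It is now known for the following large families.

\begin{thm}[Gou\"ezel \cite{gouezel}, Dussaule \cite{dussaule}]\label{thm:known}
Property \eqref{eq:llt} holds in each of these cases.
\begin{enumerate}
\item $\Gamma$ is a non-elementary Gromov-hyperbolic group.
\item $\Gamma$ is non-elementary and relatively hyperbolic, and the first
return kernel of $\rho^{-1}\nu$ to each maximal parabolic subgroup has
spectral radius less than $1$.
\item $\Gamma$ is non-elementary and is the fundamental group of a
geometrically finite hyperbolic manifold of dimension at most $5$.
\end{enumerate}
\end{thm}

\subsection{Main results}

A continuous function $f:[0,1]\to\R_+$ vanishing at $0$ and $1$ defines the
pseudo-distance
$$d_f(s,t)=f(s)+f(t)-2\min_{[s\wedge t,s\vee t]}f .$$
The quotient $\TT_f=[0,1]/\{d_f=0\}$ is a real tree, pointed at the class
$o_f$ of $0$. When $f$ is a normalized Brownian excursion $\ee$, this is
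Aldous' Brownian continuum random tree \cite{aldous}.

Let $d$ be a left-invariant distance on $\Gamma$ with at most exponential
growth, meaning that $\#\{x:d(o,x)\le R\}\le e^{C(1+R)}$ for some $C$ and
all $R$. Any word metric will do.

\begin{thm}\label{thm:main}
Suppose that $\Gamma$ is non-amenable and that \eqref{eq:llt} holds. There
is a constant $\sigma=\sigma(\Gamma,\nu,d)\in(0,\infty)$ such that
$$\Big(\RR_n,\frac{d}{\sqrt{2n}},o\Big)\cvd(\TT_\ee,\sigma d_\ee,o_\ee)$$
for the pointed Gromov--Hausdorff topology.
\end{thm}

We prove a more precise statement. Set
$d_{(n)}(s,t)=d(Z_{2ns},Z_{2nt})/\sqrt{2n}$ when $2ns$ and $2nt$ are
integers, and interpolate bilinearly. Then
\begin{equation}\label{eq:joint}
d_{(n)}\cvd\sigma d_\ee\qquad\text{in }\mathcal C([0,1]^2,\R).
\end{equation}
In particular, the radial process $d_{(n)}(0,\cdot)$ converges to
$\sigma\ee$, jointly with the range.

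Let us comment on the statement. It applies to all the walks of Theorem
\ref{thm:known}. Among these are all symmetric, finitely supported,
generating walks on hyperbolic groups, and also on hyperbolic knot groups,
which contain $\Z^2$. The main point, however, is that curvature plays no
role: the asymptotics of the single sequence $(p_{2n})$ determine the
limiting shape. Non-amenability cannot be dropped, since simple random walk
on $\Z^3$ satisfies \eqref{eq:llt} and its bridge converges to a Brownian
bridge in $\R^3$. This is essentially the only other possibility. By the
theorems of Varopoulos and Gromov (see \cite{woess}), an amenable group
satisfying \eqref{eq:llt} is virtually $\Z^3$.

The tree in Theorem \ref{thm:main} can be read from the self-intersections
of the bridge, without any reference to $d$. Let $X_i=Z_{2i}$, extended to
an $n$-periodic sequence. For $0\le a\le b\le n$, let
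\begin{equation}\label{eq:D}
D_n(a,b)=\#\{(i,j):a\le i\le b\le j\le a+n,\ X_i=X_j\}
\end{equation}
be the number of self-intersections that separate $a$ from $b$. This
quantity has a scaling limit for a whole interval of exponents. For
$\alpha\in[3/2,2)$, put
$$\theta=\frac1{\alpha-1}\in(1,2],\qquad
b_\alpha=\int_0^\infty(1-e^{-t})\,t^{-\alpha}\,\dd t .$$
Let $\hh$ be the normalized excursion of the height process with branching
mechanism $\lambda^\theta$ \cite{dlg02,dlg05}, so that $\TT_\hh$ is the
stable tree of index $\theta$. For $\alpha=3/2$ we have $\hh=\sqrt2\,\ee$
and $b_\alpha=2\sqrt\pi$.

\begin{thm}\label{thm:stable}
Suppose that $\Gamma$ is non-amenable and that $u_n=\rho^{-2n}p_{2n}$ is
regularly varying with index $-\alpha$, where $\alpha\in[3/2,2)$. Then, in
the sense of finite-dimensional marginals,
$$\Big(\frac{D_n(\lfloor ns\rfloor,\lfloor nt\rfloor)}{n^2u_n}\Big)_{0\le s\le t\le1}
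\cvd\big(b_\alpha\, d_\hh(s,t)\big)_{0\le s\le t\le1}.$$
\end{thm}

Dussaule, Peign\'e and Tapie \cite{dpt} constructed walks on $\Z^3*\Z^5$
with $u_n\sim Cn^{-5/3}$, and walks on $\Z^3*\Z^6$ with
$u_n\sim Cn^{-3/2}(\log n)^{-1/2}$. In the first case Theorem
\ref{thm:stable} produces the stable tree of index $3/2$, at scale
$n^{1/3}$. In the second it produces the Brownian tree, at scale
$\sqrt{n/\log n}$.

\subsection{Motivation, methods and open questions}

Bougerol and Jeulin \cite{bj} proved that the radial part of a long bridge
converges to $\ee$ on rank one symmetric spaces and on regular trees. Chen
and Miermont \cite{cm} deduced the convergence of the range to $\TT_\ee$ in
these spaces, and Stewart \cite{stewart} independently treated regular
trees. To our knowledge, these are the only cases in the literature.
Chen and Miermont conjectured that the same limit arises in all negatively
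curved spaces that are close to homogeneous, such as hyperbolic groups.
Their evidence was the exponent $3/2$ in Gou\"ezel's theorem, which is
typical of tree enumeration. Theorem \ref{thm:main} shows that on
non-amenable groups this evidence is in fact a sufficient condition.

We keep from \cite{cm} the use of re-rooting and the final passage from
\eqref{eq:joint} to the range. Their two other tools, a radial limit
theorem and thin triangles, are not available here. We proceed as follows.
\begin{itemize}
\item On any group, the probability of a non-crossing family of
self-intersections is an explicit product of return probabilities. These
products converge to the moments of the length measure of $\TT_\hh$.
\item Crossing self-intersections are negligible. This is what fails on
$\Z^3$. We derive it from a capacity inequality, which implies that the
Green function at the spectral radius lies in weak $\ell^2$.
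\item The distance $d(X_a,X_b)$ is asymptotically a positive multiple of
$D_n(a,b)$. This follows from Kingman's theorem, applied to a stationary
sequence of self-intersections. The capacity inequality supplies both the
integrability of the increments and the positivity of the limit.
\end{itemize}

Several ingredients have classical relatives. Ordinary capacity is
comparable to cardinality on non-amenable graphs \cite{bnp}, and
Proposition \ref{prp:cap} is a version of this fact at the spectral radius.
Corollary \ref{crl:weak} is a general substitute for Gou\"ezel's bound
\cite{gouezel} on the sums of the squared Green function over spheres of a
hyperbolic group; see also \cite{dwy}. Measuring loop-erased paths by their
capacity is familiar from uniform spanning trees \cite{pr}. The infinite
loop is the discrete analogue of the process studied in \cite{abj}.

Some questions remain open. Theorem \ref{thm:stable} concerns only $D_n$,
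and we do not identify the limit of $(\RR_n,d)$ when \eqref{eq:llt} fails,
because our integrability argument needs the exact order $n^{-3/2}$. We do
not prove a converse to Theorem \ref{thm:main}. Finally, the symmetry of
$\nu$ is used throughout.

Sections \ref{sec:reroot} to \ref{sec:cap} contain the preliminary
identities and estimates. Theorem \ref{thm:stable} is proved in Section
\ref{sec:self}, the law of large numbers in Section \ref{sec:loop}, and
Theorem \ref{thm:main} in Section \ref{sec:conv}.

\section{Invariance under re-rooting and excision}\label{sec:reroot}

The assumptions of Theorem \ref{thm:stable} are in force in the rest of the
paper. In Sections \ref{sec:tight}, \ref{sec:loop} and \ref{sec:conv} we
also assume \eqref{eq:llt}. The letters $c,C$ denote positive constants
that may change from line to line.

The process $X$ is the bridge of length $n$ for $\mu=\nu*\nu$. The support
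$S$ of $\mu$ is symmetric, contains $o$, and generates a subgroup of index
at most $2$. Since $d(Z_{2i},Z_{2i+1})$ is bounded, it suffices to study
$X$, and from now on $\Gamma$ denotes this subgroup. We write $|x|$ for the
word length with respect to $S$, so that $d(o,x)\le C|x|$.

Let $w=\rho^{-2}\mu$ and $Pf(x)=\sum_sw(s)f(xs)$. The operator $P$ on
$\ell^2(\Gamma)$ is positive semidefinite and has norm $1$. A path
$\gamma=(\gamma_0,\ldots,\gamma_k)$ with steps in $S$ has length
$|\gamma|=k$ and weight $w(\gamma)=\prod_i w(\gamma_{i-1}^{-1}\gamma_i)$.
Let $u_k(x)=P^k(o,x)$ be the total weight of the paths of length $k$ from
$o$ to $x$. Then $u_k(o)=u_k$, the sequence $(u_k)$ is non-increasing, and
\begin{equation}\label{eq:u}
u_k(x)=u_k(x^{-1})\le u_k,\qquad \sum_xu_a(x)u_b(x)=u_{a+b}.
\end{equation}
For $r\le1$ we set $G_r(x)=\sum_kr^ku_k(x)$ and $G_r(x,y)=G_r(x^{-1}y)$.
We write $G=G_1$, which is finite because $\alpha>1$. For $r<1$, let
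$$\chi_r=\sum_xG_r(x)^2=\sum_k(k+1)r^ku_k,\qquad\text{and let}\qquad a_n=n^2u_n .$$
Karamata's theorems \cite{bgt} give $\chi_{1-1/n}\asymp a_n\to\infty$, and
\begin{equation}\label{eq:karamata}
\sum_{\ell\le m}(\ell+1)^{j-1}u_\ell\asymp m^ju_m\quad(j\ge2\text{ fixed}),
\qquad\sum_{\ell>m}u_\ell\asymp mu_m .
\end{equation}
Under \eqref{eq:llt} we have $a_n\sim C_0\sqrt n$ and
$\chi_r\asymp(1-r)^{-1/2}$.

We draw $\Z/n\Z$ on a circle and call a pair of distinct times a
\emph{chord}. A family of $k$ non-crossing chords with distinct endpoints
cuts the disk into $k+1$ faces. The length $|F|$ of a face $F$ is the total
length of the arcs of the circle on its boundary, the circle having length
$n$.

\begin{lmm}\label{lmm:reroot}
For every $m$, the process $(X_m^{-1}X_{m+i})_{i\in\Z}$ has the same law as
$X$. For every non-crossing family of chords with distinct endpoints,
\begin{equation}\label{eq:faces}
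\P\big(X_i=X_j\text{ for all chords }\{i,j\}\text{ of the family}\big)
=\frac1{u_n}\prod_Fu_{|F|}.
\end{equation}
\end{lmm}

\begin{proof}
A closed path $\gamma$ of length $n$ based at $o$ has probability
$w(\gamma)/u_n$. A cyclic shift followed by a translation is a
weight-preserving bijection of such paths, which gives the first claim.
For the second, some face is bounded by only one chord. After re-rooting,
this chord is $\{0,\ell\}$ and the arc of the face is $[0,\ell]$. Summing
over the first $\ell$ steps gives a factor $u_\ell$ and leaves a closed path
of length $n-\ell$ with one chord fewer. We conclude by induction.
\end{proof}

\begin{lmm}\label{lmm:boundary}
Let $\eta\in(0,1)$. Let $B_n^\eta(a,b)$ be the number of pairs $(i,j)$ in
\eqref{eq:D} such that $i$ or $j$ is within distance $\eta n$ of
$\{a,b,a+n\}$. Then
$$\limsup_{n\to\infty}\ \max_{a\le b}\ \E[B_n^\eta(a,b)]/a_n\le C\eta^{2-\alpha}.$$
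\end{lmm}

\begin{proof}
Let $\ell=\min(j-i,n-j+i)$. Then
$\P(X_i=X_j)=u_\ell u_{n-\ell}/u_n\le Cu_\ell$. For a given $\ell$ there
are at most $C\min(\ell+1,\eta n+1)$ pairs to consider. Now sum over $\ell$
using \eqref{eq:karamata}.
\end{proof}

\section{Tightness estimate}\label{sec:tight}

In this section we assume \eqref{eq:llt}. We combine Carne's inequality
\cite{carne} with an iteration in the style of Grigor'yan
\cite{grigoryan}, which retains the polynomial factor of the return
probabilities.

\begin{lmm}\label{lmm:tight}
For all $n\geq1$ and $\delta\in(0,1]$,
$$\E\Big[\max_{|i-j|\le\delta n}|X_i^{-1}X_j|\Big]\le C\delta^{1/16}\sqrt n,$$
where $0\le i,j\le n$.
\end{lmm}

\begin{proof}
If $A,B\subset\Gamma$ are at distance at least $L$, then
$\|\ind_AP^m\ind_B\|\le2e^{-L^2/2m}$. Indeed, $P^m=\E[T_{|W_m|}(P)]$, where
$W$ is simple random walk on $\Z$ and $T_j$ is the $j$-th Chebyshev
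polynomial, and $T_j(P)$ has norm at most $1$ and range at most $j$.

Let $\varphi(k,L)$ be the $\ell^2$ norm of the restriction of $u_k(\cdot)$
to $\{|x|\ge L\}$. The full norm is $u_{2k}^{1/2}\le C(k+1)^{-3/4}$. For
$k\ge1$, let $k'=\lfloor k/2\rfloor$, write
$u_k(\cdot)=P^{k-k'}u_{k'}(\cdot)$, and split $u_{k'}(\cdot)$ at radius
$3L/4$. This gives
$$\varphi(k,L)\le\varphi(k',3L/4)+Ck^{-3/4}e^{-L^2/32k}.$$
Since $\varphi(0,L)=0$ for $L>0$, iterating yields, for $L^2\ge k$,
$$\varphi(k,L)\le Ck^{-3/4}\sum_{j\ge0}2^{3j/4}e^{-(9/8)^jL^2/32k}
\le Ck^{-3/4}e^{-L^2/32k}.$$
The last bound is trivially true when $L^2<k$. By Cauchy--Schwarz, for
$1\le k\le n/2$,
$$\P(|X_k|\ge L)=\sum_{|x|\ge L}\frac{u_k(x)u_{n-k}(x)}{u_n}
\le C(n/k)^{3/4}e^{-L^2/32k}.$$
Hence $\E|X_k|^4\le Cn^2(k/n)^{5/4}$. This extends to $k\le n$, because
$|X_k|$ and $|X_{n-k}|$ have the same law.

By Lemma \ref{lmm:reroot}, the largest displacement of $X$ across the
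dyadic intervals $[m2^l,(m+1)2^l]\subset[0,n]$ therefore has $L^4$ norm at
most $C\sqrt n\,(2^l/n)^{1/16}$. An integer interval of length at most
$\delta n$ is a concatenation of dyadic intervals, with at most two of each
length $2^l\le\delta n$. Summing over $l$ completes the proof.
\end{proof}

\section{Capacity estimate}\label{sec:cap}

Let $r\in[1/2,1)$ and let $A\subset\Gamma$ be finite. Denote by
$G_r^A(x,y)$ the sum of $r^{|\gamma|}w(\gamma)$ over the paths from $x$ to
$y$ that avoid $A$, endpoints included. We define
$$\capa_r(A)=\sum_{z\in\Gamma}\big(G_r(z,z)-G_r^A(z,z)\big).$$
This is the total weight of the closed paths that meet $A$, the base point
being arbitrary.

\begin{prp}\label{prp:cap}
There is $c>0$ such that $\capa_r(A)\ge c\,\chi_r\,\#A$ for all finite $A$
and all $r\in[1/2,1)$.
\end{prp}

\begin{proof}
Let $B=AS\supset A$. Given a closed path that meets $B$, insert a step to
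$A$ and back at its first visit to $B$. This operation is injective and
changes the weight by a bounded factor. So $\capa_r(B)\le C\capa_r(A)$, and
it suffices to bound $\capa_r(B)$ from below.

Let $\EE(f)=\langle f,(I-rP)f\rangle$ and
$v_z=G_r(\cdot,z)-G_r^B(\cdot,z)$. The function $G_r^B(\cdot,z)$ vanishes
on $B$, and its image under $I-rP$ agrees with $\delta_z$ outside $B$.
Therefore $\EE(v_z)=G_r(z,z)-G_r^B(z,z)$, and
$\capa_r(B)=\sum_z\EE(v_z)$.

The positive function $\phi=G_r(\cdot)$ satisfies $rP\phi\le\phi$. Set
$t_{x,s}=\phi(xs)/\phi(x)$, so that $t_{x,s}\le 1/(rw(s))\le C$ for
$s\in S$. Expanding the square shows that, for $f\in\ell^2(\Gamma)$,
$$\frac r2\sum_{x\in\Gamma}\sum_{s\in S}\frac{w(s)}{t_{x,s}}
\big(f(xs)-t_{x,s}f(x)\big)^2
=\sum_xf(x)^2\,\frac{rP\phi(x)}{\phi(x)}-r\langle f,Pf\rangle\le\EE(f).$$
We apply this to $f=v_z$, which equals $G_r(\cdot,z)$ on $B$, and keep only
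the terms with $x\in A$. After summing over $z$ we get
$$\capa_r(B)\ge c\sum_{x\in A}\sum_{s\in S}\mu(s)
\sum_z\big(G_r(xs,z)-t_{x,s}G_r(x,z)\big)^2 .$$
Let $\beta_s=\chi_r^{-1}\sum_zG_r(z)G_r(zs)\in[0,1]$. By the symmetry of
$G_r$, the inner sum equals
$\chi_r(1-2t_{x,s}\beta_s+t_{x,s}^2)$, which is at least
$\chi_r(1-\beta_s^2)\ge\chi_r(1-\beta_s)$. Finally,
$$\sum_s\mu(s)\beta_s=\rho^2\langle\phi,P\phi\rangle/\chi_r\le\rho^2 .$$
Thus $\capa_r(B)\ge c(1-\rho^2)\chi_r\,\#A$, and $\rho<1$ by
non-amenability.
\end{proof}

\begin{crl}\label{crl:weak}
For all $t>0$ we have $\#\{x:G(x)\ge t\}\le Ct^{-2}$. Consequently, for
finite $A$ and $t\le1/2$,
\begin{equation}\label{eq:log}
\sum_{x\in A}G(x)^2\le C\log(2+\#A),\qquad
\sum_{x:\,G(x)\ge t}G(x)^2\le C\log(1/t).
\end{equation}
\end{crl}

\begin{proof}
Let $r\in[1/2,1)$ and $A=\{G_r\ge t\}$, which is a finite set. Considering
paths from $o$ to $z$ through $x$ gives
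$G_r(x)G_r(x,z)\le G(o)G_r(z)$. For $x\in A$ it follows that
$$G_r(x,z)\le G(o)\,t^{-2}\,G_r(z)\,G_r(x,o).$$
Let $F(z,x)$ be the sum of $r^{|\gamma|}w(\gamma)$ over the paths from $z$
to $x\in A$ that meet $A$ only at their last point. Then
$\sum_{x\in A}F(z,x)G_r(x,o)\le G_r(z)$, so
$$\capa_r(A)=\sum_z\sum_{x\in A}F(z,x)G_r(x,z)\le G(o)\,t^{-2}\chi_r .$$
Proposition \ref{prp:cap} now gives $\#A\le Ct^{-2}$. We let $r\uparrow1$
to obtain the first claim. It implies that the $k$-th largest value of
$G^2$ is at most $C/k$, whence \eqref{eq:log}.
\end{proof}

Our second application concerns loop-erased paths. A \emph{ladder} is a
pair $(\gamma,\gamma')$ of finite paths from $o$ with the same endpoint.
For $r<1$, let $\M_r$ be the probability measure that gives mass
$$r^{|\gamma|+|\gamma'|}\,w(\gamma)w(\gamma')/\chi_r$$
to each ladder. Given $|\gamma|=a$ and $|\gamma'|=b$, the path $\gamma$
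followed by the reversal of $\gamma'$ is a bridge of length $a+b$. We write
$\LE(\gamma)$ for the chronological loop-erasure of $\gamma$.

\begin{crl}\label{crl:le}
Assume \eqref{eq:llt}. For $r\in[1/2,1)$, we have
$\M_r[|\gamma|]\le C\chi_r^2$ and $\M_r[|\LE(\gamma)|]\le C\chi_r$.
\end{crl}

\begin{proof}
First,
$$\M_r[|\gamma|+1]\le\chi_r^{-1}\sum_k(k+1)^2r^ku_k
\le C\chi_r^{-1}(1-r)^{-3/2}\le C\chi_r^2 .$$
Next, let $\eta=(\eta_0,\ldots,\eta_m)$ be a self-avoiding path from $o$,
and put $A_l=\{\eta_0,\ldots,\eta_{l-1}\}$. A path with loop-erasure $\eta$
is obtained, in a unique way, by inserting at each $\eta_l$ a closed path
that avoids $A_l$ (see \cite{ll}). Given $\LE(\gamma)=\eta$, these closed
paths are independent, and each has a law proportional to
$r^{|\cdot|}w(\cdot)$. The mean number of vertices of the $l$-th one,
counted with multiplicity, is
$$\sum_z\frac{G_r^{A_l}(\eta_l,z)\,G_r^{A_l}(z,\eta_l)}{G_r^{A_l}(\eta_l,\eta_l)}
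=\sum_z\big(G_r^{A_l}(z,z)-G_r^{A_{l+1}}(z,z)\big).$$
The sum over $l$ telescopes, and we obtain
$$\M_r\big[\,|\gamma|+1\bigm|\LE(\gamma)=\eta\,\big]=\capa_r(A_{m+1})
\ge c\chi_r(m+1).$$
Taking expectations and using the first bound gives the result.
\end{proof}

\section{Self-intersections and stable trees}\label{sec:self}

We record the self-intersections of the bridge in the random measure
$$\xi_n=\frac1{a_n}\sum_{0\le i<j<n}\ind_{\{X_i=X_j\}}\,\delta_{(i/n,j/n)} .$$
The continuous counterpart for an excursion $f$ is the length measure
$$\Lambda_f=\int_0^\infty\dd a\sum_{(s,t)}\delta_{(s,t)},$$
where the sum is over the excursion intervals $(s,t)$ of $f$ above level
$a$. We write $\Lambda=\Lambda_\hh$. For $s<t$, the distance $d_\hh(s,t)$
is the $\Lambda$-measure of the set of intervals with exactly one endpoint
in $(s,t)$. A \emph{box} is a product $R$ of two subintervals of $[0,1]$
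such that, for some $\delta>0$, every $(s,t)\in R$ satisfies
$\delta\le t-s\le1-\delta$.

\begin{prp}\label{prp:xi}
For any boxes $R_1,\ldots,R_k$,
$$\big(\xi_n(R_l)\big)_{l\le k}\cvd\big(b_\alpha\Lambda(R_l)\big)_{l\le k}.$$
\end{prp}

The proof is by the method of moments, and we start with the limit.

\begin{lmm}\label{lmm:cont}
The measure $\E[(b_\alpha\Lambda)^{\otimes k}]$ is carried by the
non-crossing families of $k$ chords of the circle $\R/\Z$, and its density
there is $\prod_F|F|^{-\alpha}$. For every box $R$, the variable
$\Lambda(R)$ has a finite exponential moment.
\end{lmm}

\begin{proof}
Let $\bN$ be the excursion measure of the height process, and denote by
$\zeta$ the duration of the generic excursion $f$. We use the following
facts, from \cite[Section 1.3]{dlg02} and \cite[Sections 3 and 4]{dlg05}.
For $\theta=2$ they are part of It\^o's excursion theory.
\begin{itemize}
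\item Under $\bN$, the duration has density $q(t)=t^{-\alpha}/b_\alpha$.
Given $\zeta=t$, the excursion is distributed as
$t^{1-1/\theta}\hh(\cdot/t)$.
\item The local times $L^a$ of $f$ satisfy
$\int_0^\infty\dd a\,\dd L^a_s=\dd s$ on $[0,\zeta]$.
\item Fix $a>0$ and condition on the path obtained by deleting the
excursions of $f$ above $a$. Then these excursions, indexed by local time,
form a Poisson measure with intensity $\ind_{[0,L^a_\zeta]}(l)\,\dd l\,\bN$.
\end{itemize}
For an excursion interval $(s,t)$, let $f^{s,t}$ be the corresponding
excursion, and let $\hat f^{s,t}$ be the path that remains when it is
excised. Apply Mecke's formula to the Poisson measure at level $a$, and
integrate over $a$. For non-negative measurable $\Phi$ and $\Psi$ this gives
$$\bN\Big[\int\Lambda_f(\dd s,\dd t)\,\Phi(f^{s,t})\,\Psi(\hat f^{s,t},s)\Big]
=\bN[\Phi]\ \bN\Big[\int_0^\zeta\Psi(f,s)\,\dd s\Big].$$
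For $\Lambda_f^{\otimes k}$-almost every family, the intervals have distinct
endpoints and do not cross. The shortest one contains no other. When it is
excised, the others become excursion intervals of the remaining path, above
the same levels. By induction on $k$, the vector
$(\zeta,s_1,t_1,\ldots,s_k,t_k)$ therefore has density $\prod_Fq(|F|)$ under
$\bN(\dd f)\Lambda_f^{\otimes k}$. Dividing by $q(\zeta)$ and using scaling
proves the first claim.

Next, $\hh(t)$ is the $\Lambda$-measure of the intervals that contain $t$.
Any $k$ such intervals are nested, in one of $k!$ orders. Each of the $k+1$
faces then consists of a segment of $[0,t]$ and a segment of $[t,1]$, and
some face has length at least $1/(k+1)$. Using the lengths of the other $2k$
segments as variables, we find
$$\E[(b_\alpha\hh(t))^k]\le k!\,(k+1)^{1+\alpha}
\Big(\int_0^1\!\!\int_0^1(x+y)^{-\alpha}\,\dd x\,\dd y\Big)^k\le C^kk!\,,$$
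because $\alpha<2$. Finally, $\Lambda(R)$ is bounded by a finite sum of
variables $\hh(t)$.
\end{proof}

Fix $\delta>0$. Let $N_n$ be the number of chords $0\le i<j<n$ such that
$X_i=X_j$ and $\delta n\le j-i\le(1-\delta)n$. Let $Y_n$ be the number of
ordered pairs of such chords that cross or have an endpoint in common.

\begin{lmm}\label{lmm:cross}
For every $k\geq1$ and all large $n$, we have
$$\E[N_n^k]\le C_{k,\delta}\,a_n^k,\qquad \E[Y_n]\le C_\delta\,a_n\log n .$$
\end{lmm}

\begin{proof}
Let $r=1-1/n$, so that $\sum_{m\le n}u_m(x)\le4G_r(x)$.

The first bound is the usual moment estimate for intersections. For each
chord counted by $N_n$, the interval $[i,i+\delta n/2]$ contains a multiple
of $\lfloor\delta n/2\rfloor$. Re-rooting there, we bound $N_n$ by a sum of
$O(1/\delta)$ variables distributed as
$$N'=\#\{(i,j):0\le i\le(1-\delta)n,\ 0\le j\le\delta n/2,\ X_i=X_{-j}\}.$$
Expand $(N')^k$ according to the $k$ intersection points and the two orders
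in which they are visited. The portion of the bridge between the two extreme
times has length at least $\delta n/2$. By \eqref{eq:u}, its weight divided
by $u_n$ is at most $C_\delta$. Summing over the times gives
$$\E[(N')^k]\le C_{k,\delta}\sum_{z_1,\ldots,z_k}
\Big(\sum_{\tau}\prod_{l=1}^kG_r(z_{\tau(l-1)},z_{\tau(l)})\Big)^2
\le C_{k,\delta}\,k!^2\chi_r^k ,$$
where $\tau$ runs over the permutations of $\{1,\ldots,k\}$ and
$z_{\tau(0)}=o$. The last step is Cauchy--Schwarz. It remains to recall that
$\chi_r\asymp a_n$.

A pair counted by $Y_n$ yields times $t_1\le t_2\le t_3\le t_4\le t_1+n$
with $X_{t_1}=X_{t_3}$ and $X_{t_2}=X_{t_4}$. If $g_1,\ldots,g_4$ are the
successive gaps, this event has probability
$$\frac1{u_n}\sum_zu_{g_1}(z)u_{g_2}(z)u_{g_3}(z)u_{g_4}(z).$$
Any two cyclically consecutive gaps add up to at least $\delta n$. So two
opposite gaps, say $g_2$ and $g_4$, are at least $\delta n/2$. Then
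$u_{g_4}(z)\le C_\delta u_n$ and $u_{g_2}(z)\le C_\delta\min(G(z),u_n)$.
Summing over $t_1,g_1,g_2,g_3$, we get
$$\E[Y_n]\le C_\delta\,n^2\sum_zG_r(z)^2\min(G(z),u_n).$$
By \eqref{eq:log}, the points where $G(z)\ge u_n/n$ contribute at most
$Cu_n\log n$ to the sum. The other points contribute at most
$\chi_ru_n/n\le Cu_n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:xi}]
By Lemma \ref{lmm:cont}, the law of the limit is determined by its moments.
Since boxes may be repeated, it suffices to prove that
$\E[\prod_l\xi_n(R_l)]$ converges to the integral of
$\prod_F|F|^{-\alpha}$ over the non-crossing families in
$R_1\times\cdots\times R_k$. Choose one $\delta$ for all the boxes.

The variable $a_n^k\prod_l\xi_n(R_l)$ counts $k$-tuples of chords. When
$k\geq2$, at most $k^2Y_nN_n^{k-2}$ of these contain two chords that cross
or share an endpoint. Since $Y_n\le N_n^2$, Lemma \ref{lmm:cross} gives
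$$\E[Y_nN_n^{k-2}]\le\E[Y_n]^{1/2}\,\E[N_n^{2k-2}]^{1/2}=o(a_n^k).$$
By \eqref{eq:faces}, the other tuples contribute
\begin{equation}\label{eq:riemann}
n^{-2k}\sum\prod_F\frac{u_{|F|}}{u_n}
\end{equation}
to the moment, the sum being over non-crossing families in
$nR_1\times\cdots\times nR_k$ with distinct endpoints.

Let $\eta<\delta$. The ratio $u_{\lfloor xn\rfloor}/u_n$ converges to
$x^{-\alpha}$ uniformly on $[\eta,1]$. So the part of \eqref{eq:riemann} in
which all faces have length at least $\eta n$ is a Riemann sum, and it
converges to the corresponding part of the integral.

To bound the remainder, fix the combinatorial type of the family and a face
with a single arc. Use as variables the position of one endpoint and the
lengths of the other $2k-1$ arcs. Every face with a single arc has length at
least $\delta n$, so its factor is at most $C_\delta$. For a face with
$j\ge2$ arcs, \eqref{eq:karamata} shows that the sum of its factor over the
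lengths of these arcs is at most $Cn^j$. If the length of the face is less
than $\eta n$, this sum is at most $C\eta^{j-\alpha}n^j$ for large $n$. The
remainder is therefore $O(\eta^{2-\alpha})$, and we let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
For $s\le t$ and $\eta>0$, keep only those pairs of
$D_n(\lfloor ns\rfloor,\lfloor nt\rfloor)$ for which
$i/n\in[s+\eta,t-\eta]$ and $j/n\in[t+\eta,1+s-\eta]$. After reducing $j$
modulo $n$, their number is $a_n\xi_n(U_\eta)$, where $U_\eta$ is a disjoint
union of at most two boxes. By Proposition \ref{prp:xi}, $\xi_n(U_\eta)$
converges in law to $b_\alpha\Lambda(U_\eta)$, jointly for finitely many
pairs $(s,t)$. As $\eta\downarrow0$, we have
$\Lambda(U_\eta)\uparrow d_\hh(s,t)$. By Lemma \ref{lmm:boundary}, the mean
number of discarded pairs is at most $C\eta^{2-\alpha}a_n$ for large $n$.
The theorem follows.
\end{proof}

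\section{The infinite loop and a law of large numbers}\label{sec:loop}

We assume \eqref{eq:llt} from now on. For a ladder with endpoint $x$, let
$D=\#\{(i,j):\gamma_i=\gamma'_j\}$. This section is devoted to the following
comparison.

\begin{prp}\label{prp:ladder}
There is a constant $\kappa\in(0,\infty)$ such that
$(d(o,x)-\kappa D)/\chi_r$ tends to $0$ in probability under $\M_r$, as
$r\uparrow1$.
\end{prp}

\subsection{Basic properties of the infinite loop}

Let $H$ be a pointwise limit of $u_n(\cdot)/u_n$ along some subsequence. By
\eqref{eq:u}, and because $u_{n+1}/u_n\to1$,
$$H(o)=1,\qquad H(x)=H(x^{-1})\le1,\qquad PH=H .$$
In particular $H>0$. We can thus define a probability measure $\Q$ on pairs
$\omega=(\gamma,\gamma')$ of infinite paths from $o$ by
\begin{equation}\label{eq:Q}
\Q(\gamma\text{ starts with }\pi,\ \gamma'\text{ starts with }\pi')
=w(\pi)\,w(\pi')\,H(x^{-1}y),
\end{equation}
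where $x$ and $y$ are the endpoints of $\pi$ and $\pi'$. We call $\omega$
the \emph{infinite loop}. Each of $\gamma$ and $\gamma'$ is a Markov chain
with transition probabilities $w(s)H(xs)/H(x)$. This chain is transient,
since its mean number of visits to $x$ is $G(x)H(x)$.

Let $\mathcal I=\{(i,j):\gamma_i=\gamma'_j\}$ and
$$W_r=\frac1{\chi_r}\sum_{(i,j)\in\mathcal I}r^{i+j}.$$
By \eqref{eq:Q} we have $\Q((i,j)\in\mathcal I)=u_{i+j}$, so $\Q[W_r]=1$.
For $i\le i'$ and $j'\le j$, the same formula gives
\begin{equation}\label{eq:crossQ}
\Q\big((i,j),(i',j')\in\mathcal I\big)
=\sum_zu_{i+j'}(z)\,u_{i'-i}(z)\,u_{j-j'}(z)\,H(z).
\end{equation}

\begin{lmm}\label{lmm:W}
We have $\Q[W_r^2]\le4$, and $W_r\to1$ weakly in $L^2(\Q)$ as
$r\uparrow1$. The set $\mathcal I$ is almost surely infinite.
\end{lmm}

\begin{proof}
Expand $\chi_r\chi_{r'}\Q[W_rW_{r'}]$ as a sum over $(i,j)$ and $(i',j')$.
If $i\le i'$ and $j\le j'$, the probability that both pairs are in
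$\mathcal I$ is $u_{i+j}u_{i'-i+j'-j}$. These terms add up to
$\chi_{rr'}\chi_{r'}$. The terms with the opposite inequalities add up to
$\chi_{rr'}\chi_r$. In each of the two remaining cases we use
\eqref{eq:crossQ} with $u_{i+j'}(z)H(z)\le u_{i+j'}$, and obtain at most
$$\chi_{rr'}\sum_zG_r(z)G_{r'}(z)\le\chi_{rr'}\sqrt{\chi_r\chi_{r'}} .$$
Since $\chi_{rr'}\le\chi_r$, we conclude that
$$\Q[W_rW_{r'}]\le\big(1+\sqrt{\chi_r/\chi_{r'}}\big)^2 .$$
Taking $r'=r$ gives the first claim. Let $W$ be a weak limit along a
sequence $r_m\uparrow1$. Letting $r'$ and then $r$ tend to $1$ along this
sequence gives $\Q[W^2]\le1$. As $\Q[W]=1$, this forces $W=1$. Finally,
$W_r\to0$ pointwise on the event that $\mathcal I$ is finite, so this event
is null.
\end{proof}

By transience, each row and each column of $\mathcal I$ is finite. We can
therefore list its elements in lexicographic order as $(i_k,j_k)$, $k\ge0$,
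and both coordinates tend to infinity. Let $y_k=\gamma_{i_k}$. We introduce
the following probability measure on pairs $(\omega,k)$:
$$\widehat\Q_r(\dd\omega,k)=\chi_r^{-1}\,r^{i_k+j_k}\,\Q(\dd\omega).$$
It has three properties that we will use repeatedly.
\begin{itemize}
\item[(a)] The ladder $(\gamma[0,i_k],\gamma'[0,j_k])$ has law $\M_r$. This
follows from \eqref{eq:Q} and $H(o)=1$.
\item[(b)] The law of $\omega$ is $W_r\Q$. Hence, for every event $E$
depending on $\omega$ only, $\widehat\Q_r(E)\le2\,\Q(E)^{1/2}$ and
$\widehat\Q_r(E)\to\Q(E)$ as $r\uparrow1$.
\item[(c)] For any set of integers $J(\omega)$, we have
$\widehat\Q_r(k\in J)\le\Q[\#J]/\chi_r$.
\end{itemize}

\begin{lmm}\label{lmm:LEQ}
Almost surely under $\Q$, $\liminf_k|\LE(\gamma[0,i_k])|/k<\infty$.
\end{lmm}

\begin{proof}
Let $E$ be the event that this ratio tends to infinity, and fix
$\delta,A>0$. Let $E_r\subset E$ be the event on which, in addition, some
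$k\ge\delta\chi_r$ satisfies $|\LE(\gamma[0,i_k])|\le A\chi_r$. Then
$\Q(E_r)\to0$ as $r\uparrow1$. By (a), (b), (c) and Corollary \ref{crl:le},
$$\widehat\Q_r(E)\le2\,\Q(E_r)^{1/2}+(\delta+\chi_r^{-1})+C/A .$$
Letting $r\uparrow1$ gives $\Q(E)\le\delta+C/A$, so $\Q(E)=0$.
\end{proof}

The next lemma is the second and last place where non-amenability is used
directly.

\begin{lmm}\label{lmm:two}
There is an event $B$ with $0<\Q(B)<1$ such that, for
$\Q\otimes\Q$-almost every $(\omega,\tilde\omega)\in B\times B^c$, only
finitely many points are visited by both $\omega$ and $\tilde\omega$.
\end{lmm}

\begin{proof}
For $s\in S$, let $v_s(x)=H(sx)/H(x)$. This function is harmonic for the
chain $\gamma$. It is bounded by $1/w(s)$, because $H$ is symmetric and
$PH=H$. Suppose that every $v_s$ is constant. Then $H(s)H(s^{-1})=1$, so
$H=1$ on $S$. This gives $1=PH(o)=\rho^{-2}$, a contradiction.

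So some $v=v_s$ is not constant. The limit $V=\lim_iv(\gamma_i)$ exists
almost surely, and is not almost surely constant because $v(\gamma_i)$ is a
bounded martingale. The sequence $v(\gamma'_j)$ also converges, and its
limit is $V$, since $\gamma_{i_k}=\gamma'_{j_k}$ for all $k$. Two loops with
different values of $V$ have only finitely many common points. We can take
$B=\{V\le a\}$ for a suitable $a$.
\end{proof}

\subsection{Law of large numbers}

We say that a sequence $(x_k)$ converges to $\kappa$ \emph{in density} if,
for every $\eps>0$, the set $\{k:|x_k-\kappa|>\eps\}$ has asymptotic density
zero.

\begin{lmm}\label{lmm:lln}
There is a constant $\kappa\in[0,\infty)$ such that, almost surely under
$\Q$, $d(o,y_k)/k$ converges to $\kappa$ in density.
\end{lmm}

\begin{proof}
\emph{A stationary sequence.} Let $\omega=(\gamma,\gamma')$ and
$\tilde\omega=(\tilde\gamma,\tilde\gamma')$ be independent with law $\Q$.
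Extend $\gamma$ and $\gamma'$ to negative times by
$\gamma_{-i}=\tilde\gamma_i$ and $\gamma'_{-j}=\tilde\gamma'_j$. Consider
two finite paths $\pi,\pi'$, indexed by intervals containing $0$, with
$\pi_0=\pi'_0=o$. Let $x_-,x_+$ be the first and last points of $\pi$, and
$x'_-,x'_+$ those of $\pi'$. The probability that $\gamma$ and $\gamma'$
extend $\pi$ and $\pi'$ is
$$w(\pi)\,w(\pi')\,H(x_-^{-1}x'_-)\,H(x_+^{-1}x'_+).$$
This expression does not change if both paths are translated by the same
element, or if their time indices are shifted. So for each $(i,j)\in\Z^2$,
the map
$$\Theta_{i,j}(\gamma,\gamma')
=(\gamma_i^{-1}\gamma_{i+\cdot},\ \gamma_i^{-1}\gamma'_{j+\cdot})$$
sends the restriction of $\Q\otimes\Q$ to $\{\gamma_i=\gamma'_j\}$ onto its
restriction to $\{\gamma_{-i}=\gamma'_{-j}\}$.

By transience and Lemma \ref{lmm:W}, the set
$\{(i,j)\in\Z^2:\gamma_i=\gamma'_j\}$ can be listed in lexicographic order
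as $(\bar\imath_k,\bar\jmath_k)_{k\in\Z}$, with
$(\bar\imath_0,\bar\jmath_0)=(0,0)$. Put $\bar y_k=\gamma_{\bar\imath_k}$.
The map $T=\Theta_{\bar\imath_1,\bar\jmath_1}$ is invertible. It preserves
$\Q\otimes\Q$, since $\Theta_{i,j}$ maps the event that $(i,j)$ is the
successor of $(0,0)$ onto the event that $(-i,-j)$ is its predecessor.

Let $\Omega_0$ be the event that $\omega$ and $\tilde\omega$ have finitely
many common points. By transience, it is $T$-invariant. On $\Omega_0$, only
finitely many of the pairs $(\bar\imath_k,\bar\jmath_k)$ have coordinates of
opposite signs. So up to a shift of the index and finitely many terms, the
two halves of the sequence $(\bar y_k)$ are the sequences $(y_k)$ of
$\omega$ and of $\tilde\omega$.

\medskip
\emph{Integrability.} For $K\ge1$, let
$$A_K=\Omega_0\cap\big\{\gamma(-\infty,-K]\cap\gamma[K,\infty)=\varnothing\big\}.$$
These events increase to $\Omega_0$. We work on $A_K$. Let $(k_m)_{m\in\Z}$,
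with $k_0=0$, be the successive values of $k$ for which
$T^k(\gamma,\gamma')\in A_K$, and let $T_K$ be the induced map on $A_K$. By
the theorems of Kac and Birkhoff, $k_m/m$ has the same finite positive limit
as $m\to+\infty$ and as $m\to-\infty$.

We claim that for $m\geq0$ and $k\ge k_m$,
\begin{equation}\label{eq:chain}
\sum_{l=0}^{m-1}|\bar y_{k_l}^{-1}\bar y_{k_{l+1}}|
\le|\LE(\gamma[0,\bar\imath_k])|+2Km .
\end{equation}
Let $\eta$ be the loop-erasure in question. The set
$\{0,\ldots,\bar\imath_k\}$ splits into consecutive intervals
$[s_\lambda,t_\lambda]$ with
$\gamma_{s_\lambda}=\gamma_{t_\lambda}=\eta_\lambda$. Suppose that the time
$t=\bar\imath_{k_l}$ lies in $[s_\lambda,t_\lambda]$. By the definition of
$A_K$, we cannot have both $s_\lambda\le t-K$ and $t_\lambda\ge t+K$. So
$\bar y_{k_l}$ is within distance $K$ of $\eta_\lambda$. Since $\lambda$ is
non-decreasing in $l$, \eqref{eq:chain} follows.

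Apply \eqref{eq:chain} with $k_m\le k<k_{m+1}$. By Lemma \ref{lmm:LEQ}, the
Birkhoff averages of $|\bar y_{k_1}|$ under $T_K$ have a finite lower limit.
Hence the conditional expectation of $|\bar y_{k_1}|$ given the
$T_K$-invariant $\sigma$-field is almost surely finite.

\medskip
\emph{Convergence.} On each invariant set where this conditional expectation
is bounded, we apply Kingman's subadditive theorem \cite{kingman} to $T_K$
and to $T_K^{-1}$. It shows that $d(o,\bar y_{k_m})/|m|$ has a finite limit
as $m\to\pm\infty$. The two limits coincide, because
$d(o,\bar y_{k_{-m}})=d(o,\bar y_{k_m})\circ T_K^{-m}$.

So $d(o,\bar y_k)/|k|$ has a common finite limit as $k\to\pm\infty$ along
the set $J_K=\{k_m:m\in\Z\}$. This holds almost everywhere on $\Omega_0$ for
all large $K$, and the limit does not depend on $K$ because the sets $J_K$
increase. The density of $J_K$, in either direction, is the conditional
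probability of $A_K$ given the $T$-invariant $\sigma$-field. On $\Omega_0$
it tends to $1$ as $K\to\infty$. Therefore, almost everywhere on $\Omega_0$,
the sequences $d(o,y_k)/k$ associated with $\omega$ and with $\tilde\omega$
converge in density to finite limits $\kappa(\omega)$ and
$\kappa(\tilde\omega)$, and $\kappa(\omega)=\kappa(\tilde\omega)$.

By Lemma \ref{lmm:two}, $\Omega_0$ contains $B\times B^c$ up to a null set.
By Fubini's theorem, $\kappa(\omega)$ then exists almost surely and is
constant.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:ladder}]
We work under $\widehat\Q_r$, using (a). The ladder has endpoint $y_k$.

We first check that $k/\chi_r$ is tight. By Corollary \ref{crl:le}, we have
$i_k\le A\chi_r^2$ outside an event of probability at most $C/A$. In that
case $k\le\#\{(i,j)\in\mathcal I:i\le A\chi_r^2\}$. For $A\geq1$, the
$\Q$-expectation of this count is
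$\sum_{i\le A\chi_r^2}\sum_ju_{i+j}\le C\sqrt A\,\chi_r$. Markov's
inequality and (b) give tightness.

Next, for fixed $A,\eps>0$, property (c) gives
$$\widehat\Q_r\big(k\le A\chi_r,\ |d(o,y_k)-\kappa k|>\eps\chi_r\big)
\le\Q\Big[\frac1{\chi_r}\#\Big\{1\le k\le A\chi_r:
\Big|\frac{d(o,y_k)}k-\kappa\Big|>\frac\eps A\Big\}\Big].$$
The right side tends to $0$, by Lemma \ref{lmm:lln} and bounded convergence.
So $(d(o,y_k)-\kappa k)/\chi_r\to0$ in probability.

We now compare $k$ with $D$. By the definition of the lexicographic order,
$$k+1-D=\#\{(i,j)\in\mathcal I:i<i_k,\ j>j_k\}.$$
By \eqref{eq:crossQ} and $H\le1$, the $\widehat\Q_r$-expectation of this
number is at most
$$\frac1{\chi_r}\sum_z(G_r*G_r)(z)\,G_r(z)\,G(z).$$
Since $G_r*G_r\le\chi_r$, the points where $G(z)\ge1-r$ contribute at most
$C\log\frac1{1-r}$, by \eqref{eq:log}. Since $G_r*G_r=(I-rP)^{-1}G_r$, the
other points contribute at most
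$$\frac{1-r}{\chi_r}\,\big\langle(I-rP)^{-1}G_r,G_r\big\rangle\le1 .$$
The total is $o(\chi_r)$. This proves the convergence.

It remains to see that $\kappa>0$. By \eqref{eq:log} and the growth
assumption on $d$, for $\delta>0$,
$$\M_r\big(d(o,x)\le\delta\chi_r\big)
=\frac1{\chi_r}\sum_{x:\,d(o,x)\le\delta\chi_r}G_r(x)^2
\le C(\delta+\chi_r^{-1}).$$
So $d(o,x)/\chi_r$ does not tend to $0$ in probability, which rules out
$\kappa=0$.
\end{proof}

\section{Convergence}\label{sec:conv}

Proposition \ref{prp:ladder} is an average over the length of the bridge.
To pass to a given length, we look inside the bridge for a slightly shorter
loop that is typical.

\begin{lmm}\label{lmm:fixed}
If $m=m_n$ satisfies $m/n\to t\in(0,1)$, then
$\big(d(o,X_m)-\kappa D_n(0,m)\big)/\sqrt n\to0$ in probability.
\end{lmm}

\begin{proof}
Fix $\eps>0$, and call a ladder \emph{bad} if
$|d(o,x)-\kappa D|>\eps\sqrt n$. Let $\beta_n(a,b)$ be the probability that
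the bridge of length $a+b$, seen as a ladder with sides $a$ and $b$, is bad.
For $r=1-1/n$ we have
$$\M_r(\text{bad})=\frac1{\chi_r}\sum_{a,b}r^{a+b}u_{a+b}\,\beta_n(a,b)
\ge\frac c{n^2}\sum_{a+b\le n}\beta_n(a,b).$$
By Proposition \ref{prp:ladder}, the last sum is $o(n^2)$.

Let $0<\eta'<\eta<\min(t,1-t)/2$, and consider the box
$R=[\eta',\eta]\times[1-\eta,1-\eta']$. If $(i,j)\in nR$ and $X_i=X_j$, then
$X[i,m]$ and the reversal of $X[m,j]$ form a ladder after translation by
$X_i^{-1}$. We call the chord $(i,j)$ bad or good according to whether this
ladder is bad or not. Given $X_i=X_j$, the translate of $X[i,j]$ is a bridge
of length $j-i$. So the mean number of bad chords is
$$\sum_{(i,j)\in nR}\frac{u_{j-i}\,u_{n-j+i}}{u_n}\,\beta_n(m-i,j-m)
\le C_{\eta'}\,u_n\sum_{a+b\le n}\beta_n(a,b)=o(a_n).$$
On the other hand, the number of $(i,j)\in nR$ with $X_i=X_j$, divided by
$a_n$, converges in law to $b_\alpha\Lambda(R)$ by Proposition
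\ref{prp:xi}. So a good chord exists with probability at least
$\P(\Lambda(R)>0)-o(1)$. As $\eta'\downarrow0$, $\Lambda(R)$ increases to
$\min_{[\eta,1-\eta]}\hh$, which is almost surely positive. Hence, with
probability tending to $1$, there is a good chord with $i\le\eta n$ and
$j\ge(1-\eta)n$.

On this event,
$$|d(o,X_m)-\kappa D_n(0,m)|
\le\eps\sqrt n+\max_{i\le\eta n}d(o,X_i)+\kappa B_n^\eta(0,m).$$
By Lemmas \ref{lmm:tight} and \ref{lmm:boundary}, the last two terms have
total mean at most $C\eta^{1/16}\sqrt n$ for large $n$. Since $\eps$ and
$\eta$ are arbitrary, the lemma follows.
\end{proof}

We can now prove \eqref{eq:joint} and Theorem \ref{thm:main}. By Lemma
\ref{lmm:fixed} and re-rooting, whenever $0\le s<t\le1$ and $t-s<1$,
$$d_{(n)}(s,t)-\kappa\,\frac{D_n(\lfloor ns\rfloor,\lfloor nt\rfloor)}{\sqrt{2n}}
\longrightarrow0\qquad\text{in probability}.$$
We apply Theorem \ref{thm:stable} with $a_n\sim C_0\sqrt n$,
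$b_\alpha=2\sqrt\pi$ and $\hh=\sqrt2\,\ee$. It shows that the
finite-dimensional marginals of $d_{(n)}$ converge to those of
$\sigma d_\ee$, where
$$\sigma=2\sqrt\pi\,C_0\,\kappa\in(0,\infty).$$
By the triangle inequality, the modulus of continuity of $d_{(n)}$ is
controlled by Lemma \ref{lmm:tight}. Also $d_{(n)}(0,0)=0$. So the laws of
$d_{(n)}$ are tight in $\mathcal C([0,1]^2,\R)$, and \eqref{eq:joint}
follows.

By Skorokhod's representation theorem, we may assume that
\eqref{eq:joint} holds almost surely. For each $t\in[0,1]$, pair the point
$Z_{\lfloor2nt\rfloor}$ with the class of $t$ in $\TT_\ee$. This defines a
correspondence \cite[Section 7.3]{bbi} between $(\RR_n,d/\sqrt{2n})$ and
$(\TT_\ee,\sigma d_\ee)$ which matches $o$ with $o_\ee$. Its distortion is
at most $\|d_{(n)}-\sigma d_\ee\|_\infty+C/\sqrt n$, and this tends to $0$.
Theorem \ref{thm:main} is proved.\qed

\end{document}
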